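\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\se}{\mathsf e}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\re}{\operatorname{Re}}

\title[Landau damping with confinement]{Landau damping and enhanced dissipation for the linearized Vlasov-Poisson-Fokker-Planck system with confinement}
\author{Claude}
\date{Autonomous unpublished manuscript}

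\begin{document}

\begin{abstract}
We consider the Vlasov-Poisson-Fokker-Planck system in dimensions two and three, linearized around its equilibrium in the external potential $|x|^\alpha$, $1<\alpha<2$. For every mass, the collisionless operator has purely absolutely continuous spectrum away from its kernel, so that the electric field is Landau damped. For a small collision frequency $\nu$, we describe each solution uniformly in time. Its non-stationary part is dissipated exactly on the time scale $\nu^{-1/3}$, and the rest follows an orbit-averaged equation on the time scale $\nu^{-1}$. These conclusions fail for $\alpha=2$. We assume no Penrose-type condition and no symmetry of the perturbation: resonances with fast particles force the X-ray transform of an undamped potential to vanish.
\end{abstract}

\keywords{Vlasov-Poisson-Fokker-Planck system, confinement, Landau damping, enhanced dissipation, embedded eigenvalues, X-ray transform.}
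\subjclass[2020]{Primary: 35Q83. Secondary: 35Q84; 35B40; 47A40; 82D10.}
\maketitle

\section{Introduction and main results}

A cloud of charged particles which is held by an external potential $V$ and collides with a thermal bath at frequency $\nu\ge0$ is governed by the \emph{Vlasov-Poisson-Fokker-Planck system}
\begin{equation}\tag{VPFP}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf-(\nabla_xV+\nabla_x\phi)\cdot\nabla_vf=\nu\,\big(\Delta_vf+\nabla_v\cdot(v\,f)\big)\,,\\
-\Delta_x\phi=\int_{\R^d}f\,dv\,.
\end{gathered}
\end{equation}
We take $(x,v)\in\R^d\times\R^d$ with $d\in\{2,3\}$, and $V(x)=|x|^\alpha$ with $\alpha>1$. For each mass $M>0$ there is a unique Maxwell-Boltzmann equilibrium
\[
f_\star=\rho_\star(x)\,\frac{e^{-|v|^2/2}}{(2\pi)^{d/2}}\,,\quad\rho_\star=e^{-W}\,,\quad W=V+\phi_\star\,,\quad-\Delta_x\phi_\star=\rho_\star\,,
\]
see \cite{ADLT,Dol}. Writing $f=f_\star\,(1+h)$ and keeping the terms of first order in $h$, we obtain
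\begin{equation}\label{Lin}
\partial_th+\sT h=\nu\,\sL h\,,
\end{equation}
where
\begin{gather*}
\sT h:=\sT_0h+v\cdot\nabla_x\psi_h\,,\quad\sT_0:=v\cdot\nabla_x-\nabla_xW\cdot\nabla_v\,,\\
\sL:=\Delta_v-v\cdot\nabla_v\,,\quad-\Delta_x\psi_h=\int_{\R^d}h\,f_\star\,dv\,.
\end{gather*}
Let $d\mu:=f_\star\,dx\,dv$ and let $\cH$ be the space of complex valued functions of $\mathrm L^2(d\mu)$ with zero average. We use the two equivalent norms
\[
\|h\|_0^2:=\int|h|^2\,d\mu\,,\quad\|h\|^2:=\|h\|_0^2+\int_{\R^d}|\nabla_x\psi_h|^2\,dx\,.
\]
For the second one, $\sT$ is skew-adjoint and \eqref{Lin} defines a contraction semigroup $\sS_\nu(t)$.

Addala, Dolbeault, Li and Tayeb proved in \cite{ADLT} that this norm decays exponentially when $\nu=1$, and uniformly in the diffusion limit. Hot plasmas are in the opposite regime, $\nu\ll1$. On a torus it is known that the field is then damped long before collisions act, and that collisions act much earlier than $\nu^{-1}$. Whether these two effects survive in the whole space with a confining potential is left open in \cite[Section~1]{ADLT}. We show that they do for $1<\alpha<2$, whatever the mass, and that they do not for $\alpha=2$.

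A trapped plasma has many stationary states, which cannot be damped without collisions. We shall see that $\cN:=\ker\sT$ consists of the $h\in\cH$ such that $h+\psi_h$ depends only on the energy $E:=\frac12|v|^2+W(x)$ and on the angular momentum $x\wedge v$. Let $\sP$ be the orthogonal projection onto $\cN$. Our main result concerns the case $\nu=0$.

\begin{theorem}\label{Thm:Main}
Let $d\in\{2,3\}$, $1<\alpha<2$ and $M>0$. The restriction of $\sT$ to $\cN^\perp$ has purely absolutely continuous spectrum. For every $h_0\in\cH$, the function $h(t)=e^{-t\sT}h_0$ satisfies
\[
\lim_{t\to+\infty}\big\|\nabla_x\psi_{h(t)}-\nabla_x\psi_{\sP h_0}\big\|_{\mathrm L^2(\R^d)}=0\,.
\]
Moreover, there is a unique $h_+\in\cN^\perp$ such that $\|h(t)-\sP h_0-e^{-t\sT_0}h_+\|\to0$ as $t\to+\infty$.
\end{theorem}

In particular the plasma has no undamped oscillation, however strong the self-consistent field is. To include collisions, let $\overline\sL$ be the nonpositive self-adjoint operator on $\cN$ associated with the quadratic form $-\|\nabla_vh\|_0^2$. This is the \emph{orbit-averaged} Fokker-Planck operator.

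\begin{theorem}\label{Thm:Weak}
Under the assumptions of Theorem~\ref{Thm:Main}, there is an injective nonnegative self-adjoint operator $\sA$ on $\cN^\perp$, which commutes with $\sT$, such that for every $h_0\in\cH$,
\begin{equation}\label{Uniform}
\lim_{\nu\to0_+}\ \sup_{t\ge0}\Big\|\sS_\nu(t)\,h_0-e^{\nu t\overline\sL}\,\sP h_0-e^{-t\sT}\,e^{-\frac13\nu t^3\sA}\,(\Id-\sP)\,h_0\Big\|=0\,.
\end{equation}
\end{theorem}

The operator $\sA$ is unitarily equivalent to the multiplication by the explicit functions \eqref{ak} below. The three time scales $1$, $\nu^{-1/3}$ and $\nu^{-1}$ can be read on \eqref{Uniform}.

\begin{corollary}\label{Cor}
Under the same assumptions, let $h^\nu(t)=\sS_\nu(t)\,h_0$ and $\overline h(t)=e^{t\overline\sL}\,\sP h_0$.
\begin{itemize}
\item[(i)] Landau damping is uniform with respect to small $\nu$:
\[
\lim_{t_0\to+\infty}\ \limsup_{\nu\to0_+}\ \sup_{t\ge t_0}\big\|\nabla_x\psi_{h^\nu(t)}-\nabla_x\psi_{\overline h(\nu t)}\big\|_{\mathrm L^2(\R^d)}=0\,.
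\]
\item[(ii)] If $0\neq h_0\in\cN^\perp$, then $\|h^\nu(t_\nu)\|\to0$ as $\nu\to0_+$ if and only if $\nu\,t_\nu^3\to+\infty$.
\item[(iii)] There is a rate $\gamma(\nu)$, with $\gamma(\nu)/\nu\to+\infty$ as $\nu\to0_+$, such that
\[
\|h^\nu(t)\|\le2\,e^{-\gamma(\nu)\,t}\,\|h_0\|\quad\forall\,t\ge0
\]
for all $h_0\in\cH$ which are odd under $(x,v)\mapsto(-x,-v)$.
\end{itemize}
\end{corollary}

\medskip On the torus, nonlinear \emph{Landau damping} near homogeneous equilibria is due to C.~Mouhot and C.~Villani \cite{MV}. Weak Fokker-Planck collisions were included by I.~Tristani \cite{Tri} and by J.~Bedrossian \cite{Bed}, who established the enhanced dissipation on the time scale $\nu^{-1/3}$. See \cite{CLN} for Landau collisions and \cite{ZZ} for recent stability thresholds. These works use the Fourier transform in $x$. It reduces the linear problem to scalar Volterra equations, to which the Penrose criterion applies.

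There is no such reduction around an inhomogeneous equilibrium, and the main obstacle is to exclude eigenvalues embedded in the continuous spectrum. The closest results that we know are of three kinds. E.~Faou, R.~Horsin and F.~Rousset \cite{FHR} prove damping for the Vlasov-HMF model under a Penrose-type condition. B.~Despr\'es \cite{Des}, in dimension one, and R.~Weder \cite{Wed}, for spherically symmetric perturbations of galaxies, develop a scattering theory, which governs the absolutely continuous subspace. M.~Had\v zi\'c, G.~Rein, M.~Schrecker and C.~Straub \cite{HRSS} and M.~Had\v zi\'c and M.~Moreno \cite{HM} exclude eigenvalues for equilibria which are small in a suitable sense, under spherical symmetry or in dimension one; see also \cite{CL} near the vacuum. To our knowledge, Theorem~\ref{Thm:Main} is the first damping result for a trapped equilibrium in dimension two or three which needs no smallness, no spectral assumption and no symmetry of the perturbation.

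The idea of the proof is the following. An undamped potential of frequency $\omega$ cannot exchange energy with the orbits which resonate with $\omega$. This necessary condition is already exploited in \cite{HRSS,HM}. When $\alpha<2$, periods tend to infinity with the energy, so there are resonant orbits of arbitrarily large energy for each impact parameter, and all of them are populated. They cross the cloud almost instantaneously, along straight lines. Hence the integral of the potential vanishes on every line, and the potential is zero. High velocity limits are used in a similar way to produce an X-ray transform in the inverse scattering method of V.~Enss and R.~Weder \cite{EW}. The two-stage relaxation in Theorem~\ref{Thm:Weak} is analogous to the one described by P.~Rhines and W.~Young \cite{RY} for a passive scalar within closed streamlines. An orbit-averaged Kramers equation is formally derived in \cite{CS}.

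\medskip Section~\ref{Sec:Abstract} contains an abstract result on resonances, which covers eigenvalues and singular continuous spectrum at once. The equilibrium, the scalar product and the orbits are studied in Section~\ref{Sec:Setting}. Theorem~\ref{Thm:Main} is proved in Section~\ref{Sec:Proof} and Theorem~\ref{Thm:Weak} in Section~\ref{Sec:Weak}. In Section~\ref{Sec:Last} we prove Corollary~\ref{Cor}, examine the case $\alpha=2$, and list what remains open.

\medskip We write $r=|x|$ and identify radial functions with functions of $r$. The scalar products of $\|\cdot\|$ and $\|\cdot\|_0$ are $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle_0$. Orthogonality refers to the first one unless otherwise stated. Constants $C$ and $c$ are positive and may change from line to line.

\section{Resonances and singular spectrum}\label{Sec:Abstract}

In this section $\sT$ is any skew-adjoint operator on a separable Hilbert space $\cH$, and $\Psi$ is a linear map from $\cH$ to another separable Hilbert space $\cX$. In the application, $\Psi h$ will be the potential $\psi_h$. We make two assumptions.

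\smallskip\noindent$\rhd$ \emph{Smoothing} (H1): $\Psi$ is a Hilbert-Schmidt operator.

\smallskip\noindent$\rhd$ \emph{Coupling to a continuum of oscillators} (H2): there are an open set $\cO\subset\R^2$, with points $J=(b,\lambda)$, a real function $\varpi\in C^1(\cO)$, and continuous linear maps $h\mapsto\widehat h$ from $\cH$ to $\mathrm L^2_{\rm loc}(\cO)$ and $\psi\mapsto\widehat\psi$ from $\cX$ to $C(\cO)$, such that every trajectory $h(t)=e^{-t\sT}h_0$ solves
\[
\partial_t\widehat h+i\,\varpi\,\widehat h=-\,i\,\varpi\,\widehat{\Psi h}\,.
\]

Fix $h_0\in\cH$ and let $\sigma$ be its spectral measure, so that $\langle e^{-t\sT}h_0,h_0\rangle=\int e^{-i\omega t}\,d\sigma(\omega)$. The map $F\mapsto F(-i\sT)\,h_0$ is an isometry from $\mathrm L^2(d\sigma)$ into $\cH$. By (H1), its composition with $\Psi$ has a kernel $\omega\mapsto\psi_\omega$ in $\mathrm L^2(d\sigma;\cX)$, that is,
\begin{equation}\label{Kernel}
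\Psi\,F(-i\sT)\,h_0=\int_\R F(\omega)\,\psi_\omega\,d\sigma(\omega)\quad\forall\,F\in\mathrm L^2(d\sigma)\,.
\end{equation}
We say that $(b_0,\lambda_0)\in\cO$ is a \emph{resonance} for $\omega$ if, near $\lambda_0$, the function $\varpi(b_0,\cdot)-\omega$ is positive on one side of $\lambda_0$ and negative on the other. The next result is in the spirit of Aronszajn's description of singular spectra under rank one perturbations \cite{Aro}. It needs no upper bound on a resolvent.

\begin{proposition}\label{Prop:Res}
Assume that {\rm(H1)--(H2)} hold and that $\sigma$ is singular with respect to Lebesgue's measure. Then for $\sigma$-almost every $\omega\ne0$, the function $\widehat\psi_\omega$ vanishes at all resonances for $\omega$.
\end{proposition}

\begin{proof}
Suppose that $\omega\neq0$ and that $\widehat\psi_\omega$ does not vanish at some resonance. By continuity there are a compact rectangle $B=B_1\times B_2\subset\cO$ with rational corners, an open interval $I\ni\omega$ with rational endpoints, $z\in\{\pm1,\pm i\}$ and an integer $N\ge1$ such that
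\begin{gather}
\varpi\neq0\ \mbox{ on }B\,,\qquad I\subset\varpi(b,B_2)\quad\forall\,b\in B_1\,,\label{Box}\\
\re\big(z\,\widehat\psi_\omega\big)\ge1/N\ \mbox{ on }B\,.\label{Pos}
\end{gather}
There are countably many $(B,I,z,N)$. It is therefore enough to fix one which satisfies \eqref{Box}, and to prove that the Borel set $A$ of all $\omega\in I$ satisfying \eqref{Pos} has $\sigma(A)=0$.

Let $h(t)=e^{-t\sT}\,\mathbf 1_A(-i\sT)\,h_0$. By (H2) and \eqref{Kernel},
\[
e^{i\varpi t}\,\widehat h(t)-e^{-i\varpi t}\,\widehat h(-t)=-\,i\,\varpi\int_{-t}^t\int_Ae^{i(\varpi-\omega)t'}\,\widehat\psi_\omega\,d\sigma(\omega)\,dt'\,.
\]
The left-hand side is bounded in $\mathrm L^2(B)$ uniformly in $t$. We multiply by $\eta\,e^{-\eta t}$ and integrate over $t>0$. With the Poisson kernel $P_\eta(y)=\frac1\pi\frac\eta{\eta^2+y^2}$, we find that
\[
J\mapsto\int_AP_\eta\big(\varpi(J)-\omega\big)\,\widehat\psi_\omega(J)\,d\sigma(\omega)
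\]
is bounded in $\mathrm L^2(B)$ uniformly in $\eta>0$. By \eqref{Pos}, so is $(P_\eta*\sigma_A)\circ\varpi$, where $\sigma_A:=\mathbf 1_A\,\sigma$. By \eqref{Box} and the area formula in the variable $\lambda$,
\[
|B_1|\int_I(P_\eta*\sigma_A)^2\,dy\le\sup_B|\partial_\lambda\varpi|\int_B(P_\eta*\sigma_A)^2\big(\varpi(J)\big)\,dJ\le C\,.
\]
Letting $\eta\to0_+$, we see that $\sigma_A$ has a density in $\mathrm L^2(I)$. As it is singular, it is zero.
\end{proof}

\section{Functional setting}\label{Sec:Setting}

From here to the proof of Corollary~\ref{Cor}, we assume that $d\in\{2,3\}$, $1<\alpha<2$ and $M>0$.

\subsection{The equilibrium}

The potential $\phi_\star$ is of class $C^2$, see \cite[Section~3.2]{ADLT}, and it is radial by uniqueness. Hence
\begin{equation}\label{Wprime}
W'(r)=\alpha\,r^{\alpha-1}-r^{1-d}\int_0^r\rho_\star(y)\,y^{d-1}\,dy\,,
\end{equation}
and $\rho_\star\le C\,e^{-c\,r^\alpha}$. Since $W$ solves the ordinary differential equation $\Delta W=\Delta V-e^{-W}$, it is real analytic for $r>0$.

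\begin{lemma}\label{Lem:W}
For $r>0$, we have $0<W'(r)\le\alpha\,r^{\alpha-1}$ and $(r^2\,W')'\ge0$.
\end{lemma}

\begin{proof}
The function $q:=\log(\rho_\star/\Delta V)=-W+(2-\alpha)\log r+{\rm const}$ tends to $-\infty$ as $r\to0$ and as $r\to+\infty$. At a maximum point,
\[
0\ge\Delta q=\rho_\star-\Delta V+(2-\alpha)\,(d-2)\,r^{-2}\ge\rho_\star-\Delta V\,.
\]
Thus $q\le0$ everywhere. This means that $\Delta W\ge0$, so that $r^{d-1}\,W'$ is nondecreasing. By \eqref{Wprime} it is positive near $r=0$. The claims follow from \eqref{Wprime} and $d\le3$.
\end{proof}

\subsection{The scalar product and the Poisson equation}\label{Sec:Poisson}

We split $\cH=\bigoplus_{\ell\ge0}\cH_\ell$ according to the action of the rotations $(x,v)\mapsto(Rx,Rv)$. Here $\cH_\ell$ is the isotypic component which corresponds to the spherical harmonics of degree $\ell$. Below, $Y$ denotes such a harmonic, normalized in $\mathrm L^2(\mathbb S^{d-1})$. We shall use twice the following fact: an operator with values in a space $\mathrm L^2(dm(r))$ is Hilbert-Schmidt if its evaluation at $r$ is a linear form whose norm, as a function of $r$, belongs to $\mathrm L^2(dm(r))$.

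Let $\mathcal E$ be the space of functions $\zeta(x)$, modulo constants, with norm $\|\nabla\zeta\|_{\mathrm L^2(\R^d)}$. Let $\iota\zeta$ be the representative with zero $\mu$-average. For $\zeta=u(r)\,Y$, the value of the radial Green function on the diagonal gives
\[
|u(r)|^2\le\frac{r^{2-d}}{2\,\ell+d-2}\,\|\nabla\zeta\|_{\mathrm L^2}^2\,,
\]
where we take $u(\infty)=0$ if $(d,\ell)=(3,0)$. If $(d,\ell)=(2,0)$, we use instead $|u(r)-u(1)|^2\le|\log r|\,\|\nabla\zeta\|_{\mathrm L^2}^2$. Hence $\iota:\mathcal E\to(\cH,\|\cdot\|_0)$ is Hilbert-Schmidt in each degree $\ell$, with operator norm $O(\ell^{-1/2})$. In particular $\iota$ is compact. The Poisson equation says that $\psi_h=\iota^*h$. With $\sG:=\iota\,\iota^*$, we get
\[
\langle h_1,h_2\rangle=\langle(\Id+\sG)\,h_1,h_2\rangle_0\,,
\]
and \emph{$\sG$ is nonnegative, compact, and of trace class on each $\cH_\ell$.}

We also need the behaviour of $\psi_h$ at infinity, where we normalize it to vanish. Let $(Y_j)$ be an orthonormal basis of the harmonics of degree $\ell$. Let $\cX_\ell$ be the Hilbert space of the functions
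\begin{equation}\label{X}
\psi(x)=\frac{p\cdot x}{1+|x|^2}+\widetilde\psi(x)\,,\quad\widetilde\psi=\sum_ju_j(r)\,Y_j\,,\quad u_j(\infty)=0\,,
\end{equation}
with squared norm $|p|^2+\sum_j\int_0^\infty r^4\,|u_j'|^2\,dr$. The dipole $p\in\mathbb C^d$ is required to be zero unless $(d,\ell)=(2,1)$. Such functions are continuous away from the origin, and
\begin{equation}\label{Decay}
|u_j(r)|\le\int_r^\infty|u_j'|\,dy\le r^{-3/2}\,\|\psi\|_{\cX_\ell}\,.
\end{equation}

\begin{lemma}\label{Lem:HS}
The map $h\mapsto\psi_h$ is a Hilbert-Schmidt operator from $\cH_\ell$ to $\cX_\ell$.
\end{lemma}

\begin{proof}
Let $\varrho(r)\,Y$ be a component of $\int h\,f_\star\,dv$ and let $u(r)\,Y$ be its potential. Then $\int_0^\infty|\varrho|^2\,e^W\,r^{d-1}\,dr\le\|h\|_0^2$ and
\[
u'(r)=-\,(1-c_\ell)\,r^{1-d-\ell}\int_0^r\varrho\,y^{\ell+d-1}\,dy+c_\ell\,r^{\ell-1}\int_r^\infty\varrho\,y^{1-\ell}\,dy\,,
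\]
with $c_0=0$ and $c_\ell=\ell/(2\,\ell+d-2)$ for $\ell\ge1$. Hence $|u'(r)|\le r^{-1}\int_0^\infty|\varrho|\,y\,dy\le C\,r^{-1}\,\|h\|_0$. For $r\ge1$, the decay of $\rho_\star$ gives
\[
u'(r)=m(h)\,r^{1-d-\ell}+O\big(r^{-3}\,\|h\|_0\big)\,,
\]
where $m$ is a bounded linear form. It vanishes if $\ell=0$ because $h$ has zero average. If $\ell\ge1$, then $1-d-\ell\le-3$ except for $(d,\ell)=(2,1)$, and in that case the leading term is removed by the choice of $p$. Thus $|u_j'(r)|\le C\,\min\{r^{-1},r^{-3}\}\,\|h\|_0$, and this bound is square integrable against $r^4\,dr$.
\end{proof}

\subsection{The orbits}

Consider the flow of $\ddot x=-\nabla W(x)$. If $\Lambda:=|x\wedge v|>0$, the motion is planar and $r$ moves in the effective potential $W+\Lambda^2/(2\,r^2)$. By Lemma~\ref{Lem:W}, $r^3\,W'$ has a positive derivative and increases from $0$ to $+\infty$. The effective potential therefore has a single critical point, which is a nondegenerate minimum.

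We discard the radial and the circular orbits, which form a null set. Every other orbit has a distance of closest approach $b$, reached with a speed $\lambda$, and
\[
J=(b,\lambda)\in\cO:=\big\{b>0\,,\ \lambda>\sqrt{b\,W'(b)}\,\big\}\,.
\]
The set $\cO$ is connected and $J\mapsto(E,\Lambda)=(\frac12\lambda^2+W(b),\,b\,\lambda)$ is an analytic diffeomorphism onto its range. Let $\tau(J)$ be the period of $r$ and let $\Theta(J)$ be the angle swept during one period. Both are real analytic, by the implicit function theorem.

Let $\mathcal F$ be the compact manifold of orthonormal pairs $\se=(\se_1,\se_2)$ in $\R^d$, with its invariant measure $d\se$. We denote by $R_\vartheta\se$ the pair rotated by $\vartheta$ in its own plane, from $\se_1$ towards $\se_2$. Let $x(s)=x(s;J,\se)$ be the orbit with $x(0)=b\,\se_1$ and $\dot x(0)=\lambda\,\se_2$.

\begin{lemma}\label{Lem:Orbits}
We have $0<\Theta\le2\pi$ and $\Theta$ is not constant. As $\lambda\to+\infty$ with $b$ bounded, $\tau\to+\infty$ and, for each $A>0$,
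\begin{equation}\label{Line}
|x(s)-b\,\se_1-\lambda\,s\,\se_2|\le C_A\,\lambda^{\alpha-1}\,s^2\quad\mbox{if}\quad|s|\le A\,.
\end{equation}
\end{lemma}

\begin{proof}
By Binet's equation, the derivative $y$ of $1/r$ with respect to the polar angle solves
\[
y''+\big(1+\Lambda^{-2}\,r^2\,(r^2\,W')'\big)\,y=0\,.
\]
By Lemma~\ref{Lem:W} and Sturm's comparison theorem, its consecutive zeros are at most $\pi$ apart. Hence $\Theta\le2\pi$. When the orbit tends to the circle of radius $r$, we have $\Lambda^2\to r^3\,W'$ and $\Theta\to2\pi\,(3+r\,W''/W')^{-1/2}$. If $\Theta$ were constant, $W'$ would be a multiple of a power of $r$. This is incompatible with \eqref{Wprime} and $M>0$.

Along the orbit $|\dot x|\le\lambda$, so that $r\le b+\lambda\,A$ if $|s|\le A$. The bound on $W'$ gives \eqref{Line}. It also gives, for $\lambda$ large,
\[
\frac d{ds}(x\cdot\dot x)=\lambda^2-2\,\big(W(r)-W(b)\big)-r\,W'(r)\ge\lambda^2-C\,(b+\lambda\,A)^\alpha>0\,.
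\]
Hence $r$ increases on $[0,A]$ and $\tau\ge2A$.
\end{proof}

\subsection{The transport operators}\label{Sec:Transport}

We define $\sT_0$ as the generator of this measure preserving flow. It is skew-adjoint for $\langle\cdot,\cdot\rangle_0$. The space $C_c^\infty(\{\Lambda>0\})$ is invariant under the flow, hence a core in $\mathrm L^2(d\mu)$. It follows that the domain of $\sT_0$ is the set of all $h$ for which the distribution $\sT_0h$ is in $\mathrm L^2(d\mu)$. The operator $\sT_0\sG:h\mapsto v\cdot\nabla_x\psi_h$ is bounded. Thus
\[
\sT=\sT_0\,(\Id+\sG)
\]
has the same domain as $\sT_0$, and it is skew-adjoint for $\langle\cdot,\cdot\rangle$. Both operators preserve each $\cH_\ell$.

Almost every point of the phase space can be written in a unique way as $(x(s),\dot x(s))$ with $J\in\cO$, $\se\in\mathcal F$ and $|s|<\tau/2$. The coordinates $(J,\se,s+\tau)$ and $(J,R_\Theta\se,s)$ describe the same point. In these smooth coordinates, $\sT_0=\partial_s$ and
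\[
dx\,dv=\Lambda^{d-2}\,dE\,d\Lambda\,d\se\,ds\,,\quad d\mu=w(J)\,dJ\,d\se\,ds\,,
\]
for a suitable normalization of $d\se$, with $w$ smooth and positive. Choose an orthonormal basis of $\mathrm L^2(\mathcal F)$ made of smooth functions $Z_{m,j}$, $m\in\mathbb Z$, such that $Z_{m,j}(R_\vartheta\se)=e^{im\vartheta}\,Z_{m,j}(\se)$. For $k=(n,m,j)$ with $n\in\mathbb Z$, set
\[
\omega_k(J):=\frac{2\pi\,n+m\,\Theta(J)}{\tau(J)}\,,\quad\chi_k:=Z_{m,j}(\se)\,e^{i\omega_ks}\,.
\]
The functions $\chi_k$ are compatible with the above identification. Every $h\in\mathrm L^2(d\mu)$ has the expansion $h=\sum_k\widehat h_k(J)\,\chi_k$, with
\begin{equation}\label{Coef}
\widehat h_k(J)=\frac1\tau\int_{\mathcal F}\int_{-\tau/2}^{\tau/2}h\,\overline{\chi_k}\,ds\,d\se\,,\quad\|h\|_0^2=\sum_k\int_\cO|\widehat h_k|^2\,\tau\,w\,dJ\,,
\end{equation}
and $\sT_0$ acts on $\widehat h_k$ as the multiplication by $i\,\omega_k$. We call $k$ \emph{oscillating} if $(n,m)\neq(0,0)$.

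\begin{lemma}\label{Lem:Free}
If $k$ is oscillating, then $\partial_E\omega_k\neq0$ a.e., the derivative being taken at fixed $\Lambda$. The kernel of $\sT_0$ consists of the functions of $E$ and $x\wedge v$. Its orthogonal complement for $\langle\cdot,\cdot\rangle_0$ is $\cN^\perp$, and $\sT_0$ has purely absolutely continuous spectrum on it.
\end{lemma}

\begin{proof}
Let $k$ be oscillating. Since $\Theta$ is not constant, $\omega_k$ is not identically zero. By Lemma~\ref{Lem:Orbits}, $\omega_k\to0$ as $E\to+\infty$ at fixed $\Lambda$. So the analytic function $\partial_E\omega_k$ is not identically zero, and its zero set is null. The multiplication by $\omega_k$ is then absolutely continuous. The remaining modes span the functions of $J$ and of the oriented orbital plane, that is, of $E$ and $x\wedge v$. Finally $\cN=(\Id+\sG)^{-1}\ker\sT_0$, which identifies $\cN^\perp$.
\end{proof}

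In particular, the elements of $\cN$ are even under $(x,v)\mapsto(-x,-v)$, so that odd functions belong to $\cN^\perp$.

\subsection{The evolution problem}\label{Sec:Evolution}

Let $\cV:=\{h\in\cH:\nabla_vh\in\mathrm L^2(d\mu)\}$ and $\nu>0$. We recall the standard energy identity. Assume that $h\in\mathrm L^\infty_{\rm loc}(\R^+;\cH)\cap\mathrm L^2_{\rm loc}(\R^+;\cV)$ solves, in the sense of distributions,
\[
\partial_th+\sT h-\nu\,\sL h=F_1+\sL F_2\,,\quad F_1\in\mathrm L^1_{\rm loc}(\R^+;\cH)\,,\quad F_2\in\mathrm L^2_{\rm loc}(\R^+;\cV)\,.
\]
Then $h$ is continuous with values in $\cH$ and
\begin{equation}\label{Energy}
\frac12\,\frac d{dt}\|h\|^2+\nu\,\|\nabla_vh\|_0^2=\re\langle F_1,h\rangle-\re\langle\nabla_vF_2,\nabla_vh\rangle_0\,.
\end{equation}
To justify it, one first multiplies $h$ by a cut-off $\chi(E/N)$, which commutes with $\sT_0$ and has a $v$-gradient of order $N^{-1/2}$. One then mollifies in $(x,v)$. The commutator with $v\cdot\nabla_x$ vanishes in the limit by Friedrichs' lemma, and the force term causes no difficulty because $\nabla W\cdot\nabla_vh\in\mathrm L^2_{\rm loc}$. The field energy is differentiated by means of the continuity equation.

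Solutions in this class exist by Lions' variational method, as in \cite[Appendix~A]{Deg}, and they are unique by \eqref{Energy}. This defines the contraction semigroup $\sS_\nu$. On the functions of $C_c^\infty(\{\Lambda>0\})$ minus their averages, which form a core for $\sT$, the generators converge to $-\sT$ as $\nu\to0_+$. By the Trotter-Kato theorem \cite[Theorem~III.4.8]{EN},
\begin{equation}\label{TK}
\lim_{\nu\to0_+}\ \sup_{0\le t\le t_0}\|\sS_\nu(t)\,h_0-e^{-t\sT}h_0\|=0\quad\forall\,h_0\in\cH\,,\ t_0>0\,.
\end{equation}

\section{Proof of the main result}\label{Sec:Proof}

\subsection{The high energy limit}

For $\psi\in\cX_\ell$ and $\omega\in\R\setminus\{0\}$, define
\[
\kappa(b,\lambda,\se):=\lambda\int_{-\tau/2}^{\tau/2}\psi\big(x(s)\big)\,e^{-i\omega s}\,ds\,.
\]

\begin{lemma}\label{Lem:Xray}
Let $b>0$ and write $\psi$ as in \eqref{X}. As $\lambda\to+\infty$, $\kappa(b,\lambda,\se)$ is bounded uniformly in $\se$ and converges to
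\begin{equation}\label{kappa}
\kappa_\infty(b,\se)=\int_\R\widetilde\psi(b\,\se_1+y\,\se_2)\,dy+\frac{\pi\,b}{\sqrt{1+b^2}}\;p\cdot\se_1-i\,\pi\,\mathrm{sgn}(\omega)\;p\cdot\se_2\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix $A\ge1$ and let $x^0(s):=b\,\se_1+\lambda\,s\,\se_2$. By Lemma~\ref{Lem:Orbits} and $\alpha<2$, for $\lambda$ large we have $\tau>2A$ and $|x(s)-x^0(s)|\le\frac12\,|x^0(s)|$ on $[-A,A]$.

\smallskip\noindent\emph{Step 1: The outer part of the orbit.} On $[A,\tau/2]$ the radius increases from a value larger than $\lambda\,A/2$, and the direction of $x(s)$ describes an arc of length at most $\pi$. By \eqref{X} and \eqref{Decay}, the supremum and the total variation of $\psi(x(s))$ on this interval are at most $C/(\lambda\,A)$, with $C$ independent of $A$ and $\lambda$. The same holds on $[-\tau/2,-A]$. After an integration by parts, the contribution of $|s|\ge A$ to $\kappa$ is at most $C/(|\omega|\,A)$.

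\smallskip\noindent\emph{Step 2: The passage through the cloud.} Put $y=\lambda\,s$. By \eqref{Line}, $x(y/\lambda)\to b\,\se_1+y\,\se_2$ for each $y$. By \eqref{Decay}, $|\widetilde\psi(x(y/\lambda))|\le C\,(b^2+y^2)^{-3/4}$ for $|y|\le\lambda\,A$. By dominated convergence, the contribution of $\widetilde\psi$ on $|s|\le A$ tends to the first term of \eqref{kappa}.

The gradient of the dipole term is $O(|x|^{-2})$. Replacing $x(s)$ by $x^0(s)$ in this term therefore costs at most $C_A\,\lambda^{\alpha-2}$, which tends to $0$. We are left with
\[
\int_{-\lambda A}^{\lambda A}\frac{b\;p\cdot\se_1+y\;p\cdot\se_2}{1+b^2+y^2}\,e^{-i\omega y/\lambda}\,dy\longrightarrow\frac{\pi\,b\;p\cdot\se_1}{\sqrt{1+b^2}}-2\,i\;p\cdot\se_2\int_0^A\frac{\sin(\omega s)}s\,ds\,.
\]
All bounds are uniform in $\se$. We conclude by letting $A\to+\infty$.
\end{proof}

\subsection{Potentials which vanish at all resonances}

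For $\psi\in\cX_\ell$, the coefficients $\widehat\psi_k$ defined by \eqref{Coef} are continuous on $\cO$. By \eqref{Decay}, they are bounded on compact sets by $C\,\|\psi\|_{\cX_\ell}$.

\begin{lemma}\label{Lem:Injective}
Let $\psi\in\cX_\ell$ and $\omega\ne0$. Assume that, for every oscillating $k$, $\widehat\psi_k$ vanishes at all resonances of $\varpi=\omega_k$ for $\omega$. Then $\psi=0$.
\end{lemma}

\begin{proof}
Fix $b>0$ and $(m,j)$. The function $\Phi(\lambda):=\omega\,\tau(b,\lambda)-m\,\Theta(b,\lambda)$ is analytic, and $|\Phi(\lambda)|\to+\infty$ as $\lambda\to+\infty$ by Lemma~\ref{Lem:Orbits}. So there are arbitrarily large $\lambda$ at which $\Phi-2\pi\,n$ changes sign for some integer $n\ne0$. Since $\Phi-2\pi\,n=\tau\,(\omega-\omega_k)$ with $k=(n,m,j)$, these points are resonances. At each of them,
\[
0=\lambda\,\tau\,\widehat\psi_k(b,\lambda)=\int_{\mathcal F}\kappa(b,\lambda,\se)\,\overline{Z_{m,j}(\se)}\,d\se\,.
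\]
By Lemma~\ref{Lem:Xray}, the continuous function $\kappa_\infty(b,\cdot)$ is orthogonal to $Z_{m,j}$. As $b$ and $(m,j)$ are arbitrary, $\kappa_\infty\equiv0$.

When $\se_2$ is changed into $-\se_2$, only the last term of \eqref{kappa} changes sign. Hence $p=0$, and $\psi=\widetilde\psi$ has zero integral on every line which avoids the origin. It remains to recall why the X-ray transform is injective. Averaging over the lines through a point $x\neq0$ gives
\[
\int_{\R^d}\psi(x')\,|x-x'|^{1-d}\,dx'=0\,,
\]
and the integral converges absolutely by \eqref{Decay}. By Fubini's theorem, $\psi$ annihilates $|\cdot|^{1-d}*\zeta$ for every Schwartz function $\zeta$. This convolution is the Fourier multiplier $c\,|\xi|^{-1}$. So the Fourier transform of $\psi$ is supported at the origin, and $\psi$ is a polynomial. It is zero by \eqref{Decay}.
\end{proof}

\subsection{Absence of singular spectrum}

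\begin{lemma}\label{Lem:AC}
The operator $\sT$ has purely absolutely continuous spectrum on $\cN^\perp$.
\end{lemma}

\begin{proof}
The spectral projections of $\sT$ preserve each $\cH_\ell$. It is therefore enough to show that $h_0=0$ whenever $h_0\in\cH_\ell\cap\cN^\perp$ has a singular spectral measure $\sigma$. Note that $\sigma(\{0\})=0$.

We apply Proposition~\ref{Prop:Res} on $\cH_\ell$, with $\cX=\cX_\ell$ and $\Psi h=\psi_h$. Assumption (H1) is Lemma~\ref{Lem:HS}. For every oscillating $k$, the equation $\partial_th+\sT_0h=-\sT_0\sG h$ gives
\[
\partial_t\widehat h_k+i\,\omega_k\,\widehat h_k=-\,i\,\omega_k\,\widehat{(\psi_h)}_k\,,
\]
which is (H2). There are countably many $k$, and the kernel $\psi_\omega$ in \eqref{Kernel} does not depend on $k$. Hence $\psi_\omega$ satisfies the assumption of Lemma~\ref{Lem:Injective} for $\sigma$-a.e.\ $\omega$, so that $\psi_\omega=0$. By \eqref{Kernel}, the potential of $e^{-t\sT}h_0$ vanishes for all $t$. Therefore $e^{-t\sT}h_0=e^{-t\sT_0}h_0$ and
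\[
\int_\R e^{-i\omega t}\,d\sigma(\omega)=\langle e^{-t\sT_0}h_0,h_0\rangle_0\,.
\]
By Lemma~\ref{Lem:Free}, $\sigma$ is absolutely continuous. Hence $\sigma=0$.
\end{proof}

\sub section*{}
\subsection{Proof of Theorem~\ref{Thm:Main}}

By Lemma~\ref{Lem:AC} and the Riemann-Lebesgue lemma, $e^{-t\sT}(\Id-\sP)\,h_0$ converges weakly to $0$. Since $\iota^*$ is compact, its field converges to $0$ strongly in $\mathrm L^2(\R^d)$.

For the last assertion we rely on trace class scattering theory, in the spirit of \cite{Des,Wed}. We use the Belopol'skii-Birman theorem \cite[Theorem~XI.13]{RS}, which reads as follows. Let $H_1$ and $H_2$ be self-adjoint operators on two Hilbert spaces, and let $\mathcal J$ be a bounded invertible operator from the first space to the second, which maps the domain of $H_1$ onto the domain of $H_2$. Assume that, for each bounded interval $I$, the operator $\mathbf 1_I(H_2)\,(H_2\mathcal J-\mathcal JH_1)\,\mathbf 1_I(H_1)$ is of trace class and $(\mathcal J^*\mathcal J-\Id)\,\mathbf 1_I(H_1)$ is compact. Then, as $t\to+\infty$, $e^{itH_2}\mathcal Je^{-itH_1}$ converges strongly on the absolutely continuous subspace of $H_1$, and the limit is a unitary map onto the absolutely continuous subspace of $H_2$.

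We take $H_1=-i\sT_0$ on $(\cH_\ell,\|\cdot\|_0)$, $H_2=-i\sT$ on $(\cH_\ell,\|\cdot\|)$, and the identity for $\mathcal J$. Then
\[
\mathcal J^*\mathcal J-\Id=\sG\,,\quad H_2\mathcal J-\mathcal JH_1=H_2\,(\Id+\sG)^{-1}\,\sG\,,
\]
and the assumptions hold because $\sG$ is of trace class on $\cH_\ell$. We sum over $\ell$ and use Lemmas~\ref{Lem:Free} and~\ref{Lem:AC}. It follows that
\begin{equation}\label{Wave}
\Omega\,\varphi:=\lim_{t\to+\infty}e^{t\sT}\,e^{-t\sT_0}\,\varphi
\end{equation}
defines a unitary map from $(\cN^\perp,\|\cdot\|_0)$ onto $(\cN^\perp,\|\cdot\|)$, with $e^{-t\sT}\,\Omega=\Omega\,e^{-t\sT_0}$. The theorem holds with $h_+=\Omega^{-1}(\Id-\sP)\,h_0$, which is unique because $e^{-t\sT_0}$ preserves $\|\cdot\|_0$.\qed

\section{Uniform estimates in the weak collision limit}\label{Sec:Weak}

\subsection{Formal expansion}

Under the free flow, a mode $u(J)\,\chi_k$ is multiplied by $e^{-it\omega_k}$. For large $t$, the operator $\nu\,\sL$ then acts on it essentially as the multiplication by $-\nu\,t^2\,|\nabla_v\omega_k|^2$, where $\omega_k$ is seen as a function of $(x,v)$ through $(E,\Lambda)$. With $v_r:=v\cdot x/r$, we have
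\[
q_k:=|\nabla_v\omega_k|^2=\big(v_r\,\partial_E\omega_k\big)^2+\Big(\frac\Lambda r\,\partial_E\omega_k+r\,\partial_\Lambda\omega_k\Big)^2\,.
\]
This function depends only on $(J,s)$ and is $\tau$-periodic in $s$. We expect the damping to be governed by its average
\begin{equation}\label{ak}
a_k(J):=\frac1\tau\int_0^\tau q_k(J,s)\,ds\,,
\end{equation}
which is positive wherever $\partial_E\omega_k\neq0$. Let $\mathsf a$ be the operator on $\cN^\perp$ which multiplies $\widehat h_k$ by $a_k$ for each oscillating $k$, and set
\[
\sA:=\Omega\,\mathsf a\,\Omega^{-1}\,.
\]
By Lemma~\ref{Lem:Free} and \eqref{Wave}, $\sA$ is self-adjoint, nonnegative and injective, and it commutes with $e^{-t\sT}$.

\subsection{The stationary part}

The space $\cN\cap\cV$ is dense in $\cN$. Indeed $\cV\cap\ker\sT_0$ is dense in $\ker\sT_0$ by \eqref{Coef}, and $(\Id+\sG)^{-1}$ only adds a function of $x$. Hence $\overline\sL$ is well defined. If $h\in\cN$ and $\nabla_vh=0$, then $(\Id+\sG)\,h$ is a function of $x$ in $\ker\sT_0$, hence a constant, hence zero. So $\overline\sL$ is injective, and $e^{t\overline\sL}\to0$ strongly as $t\to+\infty$.

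\begin{lemma}\label{Lem:Slow}
Estimate \eqref{Uniform} holds if $h_0\in\cN$.
\end{lemma}

\begin{proof}
By density we may assume that $h_0$ is in the domain of $\overline\sL$. Let $\overline h(t)=e^{t\overline\sL}h_0$ and $H^\nu(t)=\sS_\nu(t/\nu)\,h_0$. By \eqref{Energy}, $H^\nu$ is bounded in $\mathrm L^\infty(\R^+;\cH)\cap\mathrm L^2_{\rm loc}(\R^+;\cV)$. Since $\sT H^\nu=\nu\,(\sL H^\nu-\partial_tH^\nu)$, each weak limit takes its values in $\cN\cap\cV$. For $\varphi\in\cN\cap\cV$, the polarization of \eqref{Energy} gives
\[
\frac d{dt}\langle H^\nu,\varphi\rangle=-\,\langle\nabla_vH^\nu,\nabla_v\varphi\rangle_0\,.
\]
So each weak limit is the variational solution $\overline h$, and $D^\nu:=H^\nu-\overline h$ converges weakly to $0$ in $\mathrm L^2_{\rm loc}(\R^+;\cV)$.

This difference solves $\partial_tD^\nu+\nu^{-1}\,\sT D^\nu-\sL D^\nu=\sL\overline h-\overline\sL\,\overline h$. By \eqref{Energy},
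\[
\frac12\,\|D^\nu(t)\|^2\le-\re\int_0^t\Big(\langle\nabla_v\overline h,\nabla_vD^\nu\rangle_0+\langle\overline\sL\,\overline h,D^\nu\rangle\Big)\,dt'\,.
\]
The right-hand side tends to $0$ for each $t$ and is equicontinuous in $t$. Hence $D^\nu\to0$ uniformly on each interval $[0,t_1]$. For $t\ge t_1$, we have $\|D^\nu(t)\|\le\|D^\nu(t_1)\|+2\,\|\overline h(t_1)\|$, and the last term is small if $t_1$ is large.
\end{proof}

\subsection{The oscillating part}

Fix an oscillating $k$ and a function $u\in C_c^\infty(\cO)$ such that $\partial_E\omega_k\neq0$ on its support. Let $\varphi:=u(J)\,\chi_k$. This is a smooth function on the phase space, whose support $K$ is compact. By Lemma~\ref{Lem:Free}, such functions span a dense subspace of $\cN^\perp$. In this subsection constants depend on $\varphi$, but not on $t$ or $\nu\in(0,1]$. If $g$ has a nonzero average, $\psi_g$ denotes the potential of $g$ minus its average.

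\begin{lemma}\label{Lem:Field}
If $F$ is smooth and supported in $K$, then $g=e^{-it\omega_k}F$ satisfies
\[
\|\nabla_x\psi_g\|_{\mathrm L^2(\R^d)}\le C\,t^{-5/4}\,\|F\|_{C^3}\quad\forall\,t\ge1\,.
\]
\end{lemma}

\begin{proof}
We have to estimate $\langle g,\iota\zeta\rangle_0$ when $\|\nabla\zeta\|_{\mathrm L^2}\le1$. Then $\iota\zeta$ is bounded in $\mathrm H^1_{\rm loc}(\R^d)$. We may assume that $t$ is large. Write $x=r\,\se_1$ and $v=v_r\,\se_1+\frac\Lambda r\,\se_2$, so that $dx\,dv=\Lambda^{d-2}\,dr\,dv_r\,d\Lambda\,d\se$. In these variables,
\[
\partial_{v_r}\omega_k=v_r\,\partial_E\omega_k\,,\quad\partial_r\omega_k=\big(W'-\Lambda^2\,r^{-3}\big)\,\partial_E\omega_k\,.
\]
Let $\delta=t^{-1/4}$. With a smooth cut-off in $v_r/\delta$, we split the integral into the regions $|v_r|\ge\delta$ and $|v_r|\le2\,\delta$.

In the first region we integrate by parts three times in $v_r$, a variable on which $\zeta$ does not depend. Each step gains a factor $(t\,\delta^2)^{-1}$, so this part is $O(t^{-3/2})$. In the second region $|\partial_r\omega_k|\ge c$, because $K$ contains no circular orbit. One integration by parts in $r$, which does not affect the cut-off, gives $O(\delta/t)$.
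\end{proof}

\begin{lemma}\label{Lem:Fast}
Let $g_0(t):=e^{-it\omega_k-\frac13\nu t^3a_k}\,\varphi$. For $t\ge t_0\ge1$,
\[
\|\sS_\nu(t-t_0)\,g_0(t_0)-g_0(t)\|\le C\,\big(\nu^{1/3}+t_0^{-1/4}\big)\,.
\]
\end{lemma}

\begin{proof}
On $K$ we have $a_k\ge c$. Powers of $\nu\,t^3$ can thus be absorbed in the exponential and, for $t\ge1$,
\[
(\partial_t+\sT_0-\nu\,\sL)\,g_0=\nu\,t^2\,(q_k-a_k)\,g_0+O\big(\nu\,t\,e^{-c\nu t^3}\big)\,.
\]
By \eqref{ak}, $\beta(J,s):=\int_0^s(q_k-a_k)\,ds'$ is $\tau$-periodic in $s$. It defines a smooth function near $K$, with $\sT_0\beta=q_k-a_k$. Let $g:=(1-\nu\,t^2\,\beta)\,g_0$. The leading term cancels, and
\[
(\partial_t+\sT_0-\nu\,\sL)\,g=O\big((\nu\,t+\nu^2\,t^4)\,e^{-c\nu t^3}\big)\,.
\]
All remainders are supported in $K$ and uniform on $K$. The integral in time of the last one is $O(\nu^{1/3})$. We also have $\|g-g_0\|_0\le C\,\nu\,t^2\,e^{-c\nu t^3}\le C\,\nu^{1/3}$.

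The functions $e^{it\omega_k}g(t)$ are bounded in $C^3$. By Lemma~\ref{Lem:Field}, the Poisson term satisfies $\|v\cdot\nabla_x\psi_g\|\le C\,t^{-5/4}$. Hence $g$ minus its average solves \eqref{Lin} up to a source whose norm in $\mathrm L^1((t_0,\infty);\cH)$ is at most $C\,(\nu^{1/3}+t_0^{-1/4})$. Since $g_0$ has zero average, we conclude by \eqref{Energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Weak}]
All operators in \eqref{Uniform} are contractions. By linearity, density and Lemma~\ref{Lem:Slow}, it is enough to consider $h_0=\Omega\,\varphi$ with $\varphi$ as above. Let
\[
h_{\rm app}(t):=e^{-t\sT}\,e^{-\frac13\nu t^3\sA}\,h_0=e^{-t\sT}\,\Omega\,e^{-\frac13\nu t^3\mathsf a}\,\varphi\,.
\]
The limit \eqref{Wave} is uniform on the relatively compact set $\{e^{-y\mathsf a}\varphi:y\ge0\}$. So there is a function $\epsilon(t_0)$, which is independent of $\nu$ and tends to $0$ as $t_0\to+\infty$, such that $\|h_{\rm app}(t)-g_0(t)\|\le\epsilon(t_0)$ for $t\ge t_0$. By Lemma~\ref{Lem:Fast}, for $t\ge t_0\ge1$,
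\[
\|\sS_\nu(t)\,h_0-h_{\rm app}(t)\|\le\|\sS_\nu(t_0)\,h_0-h_{\rm app}(t_0)\|+2\,\epsilon(t_0)+C\,\big(\nu^{1/3}+t_0^{-1/4}\big)\,.
\]
By \eqref{TK}, $\sS_\nu(t)\,h_0-h_{\rm app}(t)\to0$ uniformly on $[0,t_0]$ as $\nu\to0_+$. We let $\nu\to0_+$ and then $t_0\to+\infty$.
\end{proof}

\section{Enhanced dissipation and the harmonic case}\label{Sec:Last}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The set $\{e^{-y\sA}(\Id-\sP)\,h_0:y\ge0\}$ is relatively compact in $\cN^\perp$. The damping of the field in Theorem~\ref{Thm:Main} is therefore uniform on it, and (i) follows from \eqref{Uniform}. If $0\ne h_0\in\cN^\perp$, then \eqref{Uniform} gives
\[
\|h^\nu(t_\nu)\|=\big\|e^{-\frac13\nu t_\nu^3\sA}\,h_0\big\|+o(1)\,.
\]
The function $y\mapsto\|e^{-y\sA}h_0\|$ is positive and decreases to $0$. This proves (ii).

For (iii) we adapt the compactness argument of \cite{CKRZ} to a diffusion which acts only on $v$. Odd functions are preserved by $\sS_\nu$. It is enough to show that, for each $y>0$, the norm of $\sS_\nu(y/\nu)$ on odd functions is at most $1/2$ when $\nu$ is small. Indeed, we can then let $y=y(\nu)$ tend to $0$ slowly and take $\gamma(\nu)=\nu\,\log2/y(\nu)$.

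Suppose on the contrary that $\nu_n\to0$ and that $h_n$ are odd solutions with $\|h_n(0)\|\le1$ and $\|h_n(y/\nu_n)\|>1/2$. By \eqref{Energy}, there are intervals $I_n=[t_n,t_n+1]\subset[0,y/(2\,\nu_n)]$ such that
\[
\int_{I_n}\|\nabla_vh_n\|_0^2\,dt\le2/y\,.
\]
We claim that $h_n(t_n+\cdot)$ is relatively compact in $\mathrm L^2((0,1);\cH)$. Locally in $(x,v)$, the functions $(\partial_t+v\cdot\nabla_x)\,h_n$ are bounded in $\mathrm L^2_{t,x}\mathrm H^{-1}_v$. Together with the bound on $\nabla_vh_n$, this gives compactness in $\mathrm L^2_{\rm loc}$ by velocity averaging, see \cite{Bou}. Large velocities are controlled by the Gaussian inequality $\|\,|v|\,h\|_0\le C\,(\|h\|_0+\|\nabla_vh\|_0)$. To control large $x$, let $\xi:=\arctan\big(v\cdot x/\sqrt{1+r^2}\big)$. Both $\xi$ and $\nabla_v\xi$ are bounded, and
\[
\sT_0\,\xi\le C\,|v|^2-\frac{r\,W'(r)}{\sqrt{1+r^2}\,(1+|v|^2)}\,.
\]
Differentiating $\int\xi\,|h_n|^2\,d\mu$ in time, with the regularization of Section~\ref{Sec:Evolution}, we obtain
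\[
\int_{I_n}\int\frac{r\,W'(r)}{\sqrt{1+r^2}\,(1+|v|^2)}\,|h_n|^2\,d\mu\,dt\le C\,.
\]
Since $W'(r)\to+\infty$ as $r\to+\infty$, the claim follows.

Along a subsequence, $h_n(t_n+t')$ thus converges in $\cH$ for some $t'\in(0,1)$. Its limit $h_*$ is odd, so that $h_*\in\cN^\perp$. By (ii), $\sS_{\nu_n}\big(y/(2\,\nu_n)\big)\,h_*\to0$. As $\sS_{\nu_n}$ is a contraction semigroup, $h_n(y/\nu_n)\to0$, which is a contradiction.
\end{proof}

Now let $\alpha=2$. The potential of $\partial_{x_1}W$ is $-\partial_{x_1}\phi_\star$, and $\partial_{x_1}(W-\phi_\star)=2\,x_1$. Hence
\[
\sT(\partial_{x_1}W)=2\,v_1\,,\quad\sT v_1=-\,\partial_{x_1}W\,.
\]
The odd function $h=y(t)\,\partial_{x_1}W+\dot y(t)\,v_1$ therefore solves \eqref{Lin} whenever
\[
\ddot y+\nu\,\dot y+2\,y=0\,.
\]
This is the rigid oscillation of the cloud, a classical counterpart of Kohn's mode \cite{Koh}. Its field is not damped if $\nu=0$, and it decays exactly at the rate $\nu/2$ if $\nu$ is small. So Theorems~\ref{Thm:Main} and~\ref{Thm:Weak} and the three assertions of Corollary~\ref{Cor} fail at $\alpha=2$, for every mass.

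\medskip We close with three remarks on the scope of the results.
\begin{itemize}
\item[(i)] No rate can hold in Theorem~\ref{Thm:Main} uniformly on bounded sets of $\cH$, because $e^{-t\sT}$ is unitary. We have not obtained algebraic rates for smooth data, nor the order of $\gamma(\nu)$. Both seem to require finer information on the critical points of the frequencies $\omega_k$.
\item[(ii)] The proof uses $d\ge2$ for the injectivity of the X-ray transform, the radial symmetry of $V$ to describe the orbits, and $\alpha<2$ to produce resonances at high energy. It does not cover $d=1$, non-radial traps, or $\alpha>2$.
\item[(iii)] All statements concern the linearized system. The corresponding nonlinear problem in the weakly collisional regime remains open. Theorem~\ref{Thm:Main} removes its spectral obstruction, and Theorem~\ref{Thm:Weak} shows that a nonlinear theory has to follow the slowly varying stationary state $e^{\nu t\overline\sL}\,\sP h_0$ rather than $f_\star$ alone.
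\end{itemize}

\end{document}
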